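\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title{Constrained Willmore minimizers above $8\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed Riemann surface has a smooth constrained Willmore minimizer in $\R^3$ whenever the infimum energy is below $12\pi$. The previous threshold was $8\pi$. For tori of conformal class $(a,b)$ we show that the infimum is $8\pi+2\pi^2a(2-a)/b+o(1/b)$ as $b\to\infty$. Hence minimizers exist for all conformal classes outside a compact subset of the moduli space. For fixed $a>0$ and large $b$ they have energy above $8\pi$ and are not embedded. This answers a question raised by Heller and Pedit, who had found numerical evidence for such minimizers.
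\end{abstract}

\maketitle

\section{Introduction and statement of the results}

The \emph{Willmore energy} of an immersion $f\colon M\to\R^3$ of a closed surface is
\[
\W(f)=\int_M H^2\,dA,
\]
where $H$ is the mean of the principal curvatures. It is invariant under M\"obius transformations. Minimizers of every genus exist by work of Simon \cite{Simon} and of Bauer and Kuwert \cite{BauKuw}. Marques and Neves \cite{MarNev} proved Willmore's conjecture that the minimum for tori is $2\pi^2$.

Now let $M$ be a Riemann surface, and let $\omega(M)$ be the infimum of $\W$ over all smooth conformal immersions $M\to\R^3$. An immersion attaining it is a \emph{constrained Willmore minimizer}. Kuwert and Sch\"atzle \cite{KuwSch}, Kuwert and Li \cite{KuwLi} and Rivi\`ere \cite{Riv} established existence under the assumption $\omega(M)<8\pi$. In this range the Li--Yau inequality \cite{LiYau} keeps minimizing sequences from developing branch points. It also forces the minimizers to be embedded.

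Up to orientation, every torus is conformal to one of the tori
\[
T_{(a,b)}=\C/\big(2\pi\Z\oplus2\pi(a+ib)\Z\big),\qquad 0\le a\le\tfrac12,\quad b>0,\quad a^2+b^2\ge1,
\]
and we write $\omega(a,b)=\omega(T_{(a,b)})$. The homogeneous and the $2$-lobed Delaunay tori show that $\omega(0,b)<8\pi$, see \cite{KiScSc,NdiSch}. Heller and Ndiaye \cite{HelNdi1,HelNdi2} constructed and identified the minimizers for $b\neq1$ close to $1$ and small $a>0$. As $b\to\infty$ one has $\liminf\omega(a,b)\ge8\pi$ by \cite{KuwLi,Riv2}. In $\R^4$ the infimum never exceeds $8\pi$, by Lamm and Sch\"atzle \cite{LamSch}.

Much less is known in $\R^3$ far from the rectangular classes. Heller and Pedit \cite[Sections 1 and 2]{HelPed} report experiments suggesting that minimizers there have energy at least $8\pi$ and are in general not embedded. They point out that no existence proof covers such classes. They also mention evidence, going back to Schmidt \cite{Schmidt}, that $\omega\le12\pi$ for tori. We confirm these expectations for large $b$.

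\begin{The}[Main Theorem]\label{main}
Constrained Willmore minimizers of genus one in $\R^3$ have the following properties.
\begin{itemize}
\item There is $b_0$ such that every conformal class $(a,b)$ with $b\ge b_0$ contains a smooth minimizer.
\item As $b\to\infty$ we have, uniformly in $a\in[0,\frac12]$,
\begin{equation}\label{asymp}
\omega(a,b)=8\pi+\frac{2\pi^2\,a(2-a)}{b}+o\Big(\frac1b\Big).
\end{equation}
\item For every $a_0>0$ there is $b_1$ such that for $a\ge a_0$ and $b\ge b_1$ the minimizers have energy greater than $8\pi$, and none of them is embedded.
\end{itemize}
\end{The}

The first item follows from the second and from an existence theorem that holds in every genus.

\begin{The}\label{existence}
Let $M$ be a closed Riemann surface of positive genus with $\omega(M)<12\pi$. Then $\omega(M)$ is attained by a smooth conformal immersion.
\end{The}

\begin{Rem}
The Weierstrass $\wp$-function is a branched conformal map of energy $8\pi$. So the minimizers in the third item cannot be found by minimizing over branched immersions. Our constants $b_0,b_1$ are not explicit. We do not decide whether $\omega\le12\pi$, or whether minimizers exist, on the remaining compact part of the moduli space.
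\end{Rem}

We explain \eqref{asymp}, starting with a comparison. Heller and Ndiaye \cite{HelNdi2} leave the rectangular classes by means of equivariant tori. As for Pinkall's Hopf tori \cite{Pinkall}, the conformal class is then read off from the length of a curve and the area it encloses. They locate the cheapest deformation as a zero direction of the energy penalized by $a$. A similar relation between conformal class and enclosed area holds for the \emph{tangent planes of a long torus}, which need not have any symmetry.

A long torus with energy close to $8\pi$ consists of two catenoidal necks and two almost flat annuli. Along the annuli the tangent plane is free to turn slowly. Its normal traces a closed curve in $S^2$, and it turns out that $2\pi a$ is the area enclosed by this curve, modulo $2\pi$ and up to sign.

\begin{Def}
Let $\V\subset\C^3$ be the set of vectors $E=e_1+ie_2$ with $e_1,e_2\in\R^3$ orthonormal, and put $n(E)=e_1\times e_2$. A curve $E\in W^{1,2}_{loc}(\R,\V)$ is \emph{horizontal} if the Hermitian product $\langle E',E\rangle$ vanishes. It has \emph{twist} $a$ if $E(\sigma+1)=e^{2\pi ia}E(\sigma)$.
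\end{Def}

Horizontality means that $e_1'$ and $e_2'$ are parallel to $n$, and it implies $|E'|=|n'|$. We will show that $b(\W-8\pi)$ is asymptotically bounded below by $\frac12\int_0^1|E'|^2$ for such a curve, and that this bound can be attained. The constant in \eqref{asymp} is then given by the following lemma.

\begin{Lem}\label{iso}
A horizontal curve with twist $a\in[0,\frac12]$ satisfies
\[
\int_0^1|E'|^2\,d\sigma\ge4\pi^2a(2-a).
\]
If equality holds, then $n(E)$ runs once, with constant speed, through a round circle of radius $\sqrt{a(2-a)}$.
\end{Lem}

This is a form of the isoperimetric inequality for closed curves on $S^2$, compare \cite{Weiner}. The optimal curves are the profile curves of the homogeneous Hopf tori.

Several other ingredients have predecessors. Theorem \ref{existence} rests on the fact that limits of immersions into $\R^3$ have branch points of even order only. This parity is familiar from the spinor representation \cite{KusSch}, and it underlies the compactness results for Willmore surfaces at the level $12\pi$ in \cite{LauRiv,Marque}. Degenerating immersions with energy tending to $8\pi$ were recently studied in all genera by Scharrer, Schlierf and West \cite{ScScWe}. Proposition \ref{structure} below is a result of that type, which we prove in the form we need. Turning tangent planes in the necks of Willmore surfaces appear in \cite{LauRiv,LiYiZh}.

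The paper is organized as follows. Section \ref{prelim} collects the analytic results that we quote. Section \ref{twelve} proves Theorem \ref{existence}. In Section \ref{candidates} we construct tori that give the upper bound in \eqref{asymp}. Section \ref{lower} contains the lower bound and the proof of the Main Theorem. The lower bound has four steps:
\begin{enumerate}
\item a catenoid forms where the mean conformal factor is smallest;
\item after an inversion a second catenoid forms, and the remainder is flat;
\item the energy equals $8\pi$ plus two mean curvature integrals, up to $o(1/b)$;
\item these integrals control a horizontal curve with twist $a$.
\end{enumerate}
Lemma \ref{iso} is proved in the appendix.

\section{Preliminaries}\label{prelim}

\subsection{Weak conformal immersions}
A map $f\in W^{2,2}_{loc}$ from a Riemann surface to $\R^d$ is a \emph{weak conformal immersion} if, in holomorphic coordinates $z=x+iy$,
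\[
|f_x|=|f_y|=e^\lambda,\qquad f_x\perp f_y,\qquad \lambda\in L^\infty_{loc}.
\]
We denote its second fundamental form by $\mathrm{II}$ and its Gau\ss{} curvature by $K$. For $d=3$ its normal is $N$. Then
\[
-\Delta\lambda=Ke^{2\lambda},\qquad \Delta f=2He^{2\lambda}N,\qquad |\mathrm{II}|^2=4H^2-2K .
\]
The form $(H^2-K)\,dA$ is M\"obius invariant. For a torus $\int K\,dA=0$, so $\int|\mathrm{II}|^2dA=4\W$.

\emph{Convergence} of maps always means weak convergence in $W^{2,2}_{loc}$. It implies locally uniform convergence, and convergence of the first derivatives in $L^2$ along every fixed circle. The integrals of $H^2$ and $|\mathrm{II}|^2$ are lower semicontinuous when the limit is a weak conformal immersion. The following results can be found in \cite[Sections 2--4]{KuwLi} and build on \cite{Helein,MulSve}. Here $D$ is the unit disc.

\begin{The}[\cite{KuwLi}]\label{KL}\
\begin{enumerate}
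\item[(i)] There is $\varepsilon_0>0$ with the following property. Let $f_k$ be weak conformal immersions of $D$ with $\int|\mathrm{II}_k|^2dA\le\varepsilon_0$ and $\lambda_k$ bounded in $L^1$. Then $\lambda_k$ is locally bounded in $L^\infty$, and a subsequence of $f_k-f_k(0)$ converges to a weak conformal immersion.
\item[(ii)] A weak conformal immersion of $D\setminus\{0\}$ with finite area and $\int|\mathrm{II}|^2dA<\infty$ extends to $D$ in $W^{2,2}_{loc}$. There is an integer $m\ge0$, the \emph{order}, such that near $0$ the function $\lambda-m\log|z|$ is bounded, $|f(z)-f(0)|$ is comparable to $|z|^{m+1}$, and
\[
-\Delta\lambda=Ke^{2\lambda}-2\pi m\,\delta_0 .
\]
Maps with finitely many such points are called \emph{branched immersions}.
\item[(iii)] For a branched immersion $f$ of a closed surface and the inversion $I_p$ centered at $p$,
\[
\W(f)=\W(I_p\circ f)+4\pi\sum_{f(z)=p}\big(m(z)+1\big).
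\]
\item[(iv)] Let $f_k$ be weak conformal immersions of a closed Riemann surface $M$ of positive genus, with bounded energy. After composing with M\"obius transformations, a subsequence converges outside a finite set to a branched immersion $f$ of $M$, and $\W(f)\le\liminf\W(f_k)$.
\end{enumerate}
\end{The}

We also use the following regularity theorem, which involves no bound on the energy.

\begin{The}[\cite{KuwSch}]\label{KS}
A weak conformal immersion of a closed Riemann surface $M$ which minimizes $\W$ among all weak conformal immersions of $M$ is smooth.
\end{The}

\subsection{Frames along loops}
The \emph{frame} of a conformal immersion into $\R^3$ is
\[
(e_1,e_2,N)=(e^{-\lambda}f_x,\;e^{-\lambda}f_y,\;N)\in SO(3).
\]
It satisfies
\begin{equation}\label{connection}
de_1\cdot e_2=\lambda_x\,dy-\lambda_y\,dx .
\end{equation}

\begin{Lem}\label{holonomy}
Let $(e_1,e_2,N)$ be an absolutely continuous loop in $SO(3)$ such that the curve $N$ has length $\ell\le1$. Then there is an integer $m$ with
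\[
\Big|\oint de_1\cdot e_2-2\pi m\Big|\le C\ell^2,
\]
where $C$ is an absolute constant. The loop is contractible if and only if $m$ is even.
\end{Lem}

\begin{proof}
The curve $N$ stays within distance $\ell/2$ of its initial point $N_0$. Parallel transport along the geodesics from $N_0$ gives a smooth frame $(\tilde e_1,\tilde e_2)$ on the cap of radius $1/2$. The form $d\tilde e_1\cdot\tilde e_2$ vanishes at $N_0$, so its integral along $N$ is $O(\ell^2)$.

Write $e_1=\cos\theta\,\tilde e_1+\sin\theta\,\tilde e_2$. Then $de_1\cdot e_2=d\theta+d\tilde e_1\cdot\tilde e_2$, and $\theta$ changes by $2\pi m$ for some integer $m$. Contracting $N$ inside the cap deforms the loop into an $m$-fold rotation about $N_0$.
\end{proof}

\section{Existence of minimizers below $12\pi$}\label{twelve}

\begin{Lem}\label{parity}
Let $f_k\colon D\to\R^3$ be weak conformal immersions which converge on $D\setminus\{0\}$ to a branched immersion $f$ of order $m$ at $0$. Then $m$ is even.
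\end{Lem}

\begin{proof}
The frame of $f_k$ lies in $W^{1,2}_{loc}(D,SO(3))$. Smooth maps are dense in this space \cite[Section 4]{SchUhl}. Hence for almost every $r$ the frames of all the $f_k$ are contractible loops on $\{|z|=r\}$.

By Fatou's lemma, for almost every $r$ a subsequence of $\nabla f_k$ is bounded in $W^{1,2}$ on this circle and converges there uniformly to $\nabla f$. So the frame of $f$ is contractible on almost every small circle.

Since $\nabla N\in L^2$ near $0$, we can choose such radii $r\to0$ for which the length of $N$ on the circle tends to zero. By \eqref{connection} and Theorem \ref{KL}(ii) we may also assume
\[
\oint_{|z|=r}de_1\cdot e_2=2\pi m-\int_{|z|<r}K\,dA\longrightarrow2\pi m .
\]
Lemma \ref{holonomy} shows that $m$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
Take a minimizing sequence among all weak conformal immersions of $M$, and let $f$ be a limit as in Theorem \ref{KL}(iv). Then $\W(f)\le\omega(M)<12\pi$. By Theorem \ref{KL}(iii) every point has order at most $1$, and by Lemma \ref{parity} the order is even. So $f$ is a weak conformal immersion of $M$, and it is a minimizer in this class. By Theorem \ref{KS} it is smooth, and therefore $\W(f)=\omega(M)$.
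\end{proof}

\section{Construction of candidate surfaces}\label{candidates}

The map
\begin{equation}\label{spin}
S^3\subset\C^2\longrightarrow\V,\qquad q=(q_1,q_2)\longmapsto\big(q_1^2-q_2^2,\;i(q_1^2+q_2^2),\;2q_1q_2\big),
\end{equation}
is a double covering. It takes curves with $\langle q',q\rangle=0$ to horizontal curves, and for these $|E'|=2|q'|$. For $|a|<1$ let $E_a$ be the image of
\[
q(\sigma)=e^{i\pi a\sigma}\Big(\sqrt{1-|a|/2},\;\sqrt{|a|/2}\;e^{-2\pi i\operatorname{sgn}(a)\sigma}\Big).
\]
Then $E_a$ is horizontal with twist $a$, and $|E_a'|^2=4\pi^2|a|(2-|a|)$. The curve $E_a$ and its derivatives depend continuously on $a$.

\begin{Pro}\label{upper}
For every $\delta>0$ we have, uniformly in $a\in[0,\frac12]$,
\[
\omega(a,b)\le8\pi+(1+\delta)\frac{2\pi^2a(2-a)}{b}+O(b^{-2}).
\]
\end{Pro}

\begin{proof}
All constants may depend on $\delta$. Choose a small $\eta>0$ and a smooth nondecreasing function $\chi$ with $\chi(\sigma+1)=\chi(\sigma)+1$. We require that $\int_0^1\chi'^2\le1+\delta$ and that $\chi$ is constant on the interval of radius $\eta$ about each point of $\frac14\Z$.

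\emph{The surfaces.} Let $\tau'=a'+ib'$ range over the closed disc of radius $\frac14$ about $\tau=a+ib$. Put $L=\pi b'/2$ and $T=\eta b$, and define
\[
E(y)=E_{a'}\big(\chi(y/4L)\big),\qquad n=n(E),\qquad c(x,y)=\Re\big(E(y)e^{-ix}\big).
\]
Thus $c(\cdot,y)$ is the unit circle orthogonal to $n(y)$, and $c(x+2\pi a',y+4L)=c(x,y)$. Let $\vartheta$ be a smooth cutoff function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and set
\[
\rho(t)=\tfrac12e^{|t|}+\tfrac12\vartheta(|t|-T)e^{-|t|},\qquad \zeta(t)=\vartheta(|t|-T)\,t .
\]
For $j=0,1$ and $t=y-2jL\in[-L,L]$ let
\[
h_j(x,y)=\rho(t)\,c(x,y)+\zeta(t)\,n(y).
\]
For large $b$ the curve $E$ is constant on $|t|\le T+1$ and near $|t|=L$. So $h_j$ is a catenoid for $|t|\le T$, it equals $\frac12e^{|t|}c$ for $|t|\ge T+1$, and it is planar near its boundary. Define
\[
f=h_0\quad\text{on }[-L,L],\qquad f=\frac{e^{2L}}4\,\frac{h_1}{|h_1|^2}\quad\text{on }[L,3L].
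\]
Both expressions equal $\frac12e^yc$ near $y=L$. The second equals $\frac12e^{4L-y}c$ near $y=3L$. Hence $f$ extends to a smooth map of $\C/(2\pi\Z\oplus2\pi\tau'\Z)$.

\emph{The energy.} Consider $h=e^yc$. The region $t<0$ is treated in the same way after reversing $y$. By horizontality $c_y=wn$ and $n_y\cdot c=-w$ for a function $w$ with
\[
\int_0^{2\pi}w^2dx=\pi|E_y|^2,\qquad w=O(b^{-1}),\qquad w_y=O(b^{-2}).
\]
The induced metric is $e^{2y}\big(dx^2+(1+w^2)dy^2\big)$ and the normal is parallel to $n-wc$. We compute
\[
h_{xx}\cdot(n-wc)=e^yw,\qquad h_{yy}\cdot(n-wc)=e^y(w+w^3+w_y),
\]
and therefore
\[
H^2dA=\Big(w+\frac{w_y}{2(1+w^2)}\Big)^2\frac{dx\,dy}{\sqrt{1+w^2}}=\big(w^2+O(b^{-3})\big)\,dx\,dy .
\]
On $T\le|t|\le T+1$ the energy and the deviation from conformality are $O(T^2e^{-2T})$. By Gau\ss--Bonnet, $\int K\,dA=-4\pi$ for each $h_j$. The M\"obius invariance of $(H^2-K)\,dA$ now gives
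\begin{equation}\label{energycandidate}
\W(f)=8\pi+\pi\int_0^{4L}|E_y|^2dy+O(b^{-2})\le8\pi+(1+\delta)\frac{2\pi^2|a'|(2-|a'|)}{b'}+O(b^{-2}).
\end{equation}

\emph{The conformal class.} The map $f$ is an immersion with dilatation $1+O(b^{-2})$. Let $\Pi(\tau')$ be the modulus, in the upper half plane, of the marked torus with the induced metric. It depends continuously on $\tau'$. Its hyperbolic distance from $\tau'$ is at most the logarithm of the maximal dilatation, so $|\Pi(\tau')-\tau'|=O(1/b)$.

By Brouwer's theorem the map $\tau'\mapsto\tau'+\tau-\Pi(\tau')$ has a fixed point in our disc. There $\Pi(\tau')=\tau$ and $|\tau'-\tau|=O(1/b)$. The claim follows from \eqref{energycandidate}.
\end{proof}

\section{Long tori with energy close to $8\pi$}\label{lower}

Throughout this section $f_k\colon T_{(a_k,b_k)}\to\R^3$ are smooth conformal immersions with
\[
b_k\to\infty,\qquad a_k\to a,\qquad \limsup\W(f_k)\le8\pi .
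\]
We pass to subsequences without comment, and we regard all maps as defined on the cylinder $Z=\C/2\pi\Z$. The symbol $\oint$ denotes integration over $x\in[0,2\pi]$ at fixed height $y$.

For a M\"obius image $h$ of $f_k$ with conformal factor $e^\lambda$ put
\[
\Lambda^h(y)=\frac1{2\pi}\oint\lambda\,dx .
\]
This function has period $2\pi b_k$ and satisfies
\begin{equation}\label{Lambda}
2\pi(\Lambda^h)''=-\oint Ke^{2\lambda}dx .
\end{equation}
Since $\int|K|\,dA\le2\W$, the derivative $(\Lambda^h)'$ is uniformly bounded. Fourier expansion in $x$ shows that $\lambda-\Lambda^h$ is the convolution of $Ke^{2\lambda}$ with $-\frac1{2\pi}\log|1-e^{ix-|y|}|$. So $\lambda-\Lambda^h$ is uniformly bounded in $W^{1,3/2}$ on all strips of height one.

Given such maps $h_k$ and heights $y_k$, consider the \emph{rescalings}
\begin{equation}\label{rescale}
e^{-\Lambda^{h_k}(y_k)}\,h_k(x,y_k+y).
\end{equation}
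By these bounds and Theorem \ref{KL}(i), they converge, after translations in $\R^3$, to a weak conformal immersion of $Z\setminus S$. Here $S$ is the finite set where at least $\varepsilon_0$ of the measure $|\mathrm{II}|^2dA$ concentrates. The mean conformal factors converge locally uniformly to that of the limit.

\subsection{Step 1: The first neck}
By a \emph{standard catenoid} we mean a map
\[
\mathcal C(x,y)=\cosh y\,\Re(Ee^{-ix})\pm y\,n(E),\qquad E\in\V .
\]

\begin{Lem}\label{neck}
If $y_k$ is a minimum point of $\Lambda^{h_k}$, then the limit $F$ of the rescalings \eqref{rescale} is a translate of a standard catenoid.
\end{Lem}

\begin{proof}
The mean conformal factor of the limit satisfies $\Lambda^F\ge0=\Lambda^F(0)$. Let $\hat F$ be the inverse stereographic image of $F$ in $S^3\subset\R^4$. The area of a closed surface in $S^3$ is at most its Willmore energy. So by lower semicontinuity $\hat F$ has finite area and finite $\int|\mathrm{II}|^2dA$, and $\W(\hat F)\le8\pi$. By Theorem \ref{KL}(ii) it extends to a branched immersion of the sphere $Z\cup\{\pm\infty\}$.

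Both points $\pm\infty$ are mapped to the pole of the projection. Otherwise $\Lambda^F=-(m+1)|y|+O(1)$ at one end, contradicting $\Lambda^F\ge0$. Theorem \ref{KL}(iii) now shows that $F$ has $H=0$, that the pole has no other preimage, and that both ends have order zero. Thus $F$ is harmonic on all of $Z$ and grows like $e^{|y|}$ at both ends. This means that
\[
F=\Re\big(Ae^{-iz}+Be^{iz}\big)+Cy+\mathrm{const},\qquad A,B\in\C^3\setminus\{0\},\quad C\in\R^3 .
\]
In terms of the complex bilinear product, conformality reads
\[
A\cdot A=B\cdot B=A\cdot C=B\cdot C=0,\qquad C\cdot C=2A\cdot B .
\]

If $C=0$, then $A$ and $B$ are orthogonal null vectors in $\C^3$, hence proportional. Then $F_z$ has simple zeros, which Lemma \ref{parity} forbids.

So $C\ne0$, and $B=\kappa\bar A$ with $\kappa>0$. Up to a constant, $F=(e^y+\kappa e^{-y})\Re(Ae^{-ix})+Cy$. The normalization $\Lambda^F\ge0=\Lambda^F(0)$ gives $\kappa=1$, $2A\in\V$ and $|C|=1$.
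\end{proof}

\subsection{Step 2: The second neck and the flat annuli}
Let $I(p)=p/|p|^2$.

\begin{Pro}\label{structure}
After a translation in $y$ there are M\"obius images $u_k$ and $v_k=I\circ u_k$ of $f_k$, and heights $y_k^*=\pi b_k+o(b_k)$, with the following properties. Call a sequence of heights \emph{far} if its distance from $\{0,y_k^*\}+2\pi b_k\Z$ tends to infinity. No translations in $\R^3$ are applied to the rescalings below.
\begin{enumerate}
\item[(i)] The rescalings of $u_k$ at $0$ and of $v_k$ at $y_k^*$ converge on $Z$ to standard catenoids.
\item[(ii)] Let $y_k$ be far. Put $\epsilon=1$ if $y_k\in(0,y_k^*)$ and $\epsilon=-1$ if $y_k\in(y_k^*,2\pi b_k)$, modulo $2\pi b_k$. Along a subsequence the rescalings of $u_k$ and $v_k$ at $y_k$ converge on $Z$ to
\[
e^{\epsilon y}\Re(Ee^{-ix})\qquad\text{and}\qquad e^{-\epsilon y}\Re(Ee^{-ix})
\]
with the same $E\in\V$. Moreover $(\Lambda^{u_k})'(y_k)\to\epsilon$ and $(\Lambda^{v_k})'(y_k)\to-\epsilon$.
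\item[(iii)] For both $u_k$ and $v_k$, the function $\lambda-\Lambda$ is uniformly bounded. If $R_k\to\infty$, the integral of $|\mathrm{II}|^2$ over the part of the torus at distance at least $R_k$ from the two necks tends to zero.
\end{enumerate}
\end{Pro}

\begin{proof}
By Lemma \ref{neck} we may assume that $f_k$ converges to a standard catenoid $\mathcal C$ outside a finite set, and that $f_k$ omits the origin. Then $g_k=I\circ f_k$ converges to $I\circ\mathcal C$ outside this set. The mean conformal factor of $I\circ\mathcal C$ tends to $-\infty$ at both ends. Hence a minimum point $y_k^*\in(0,2\pi b_k)$ of $\Lambda^{g_k}$ has distance tending to infinity from $0$ and from $2\pi b_k$. By Lemma \ref{neck} there are $p_k\in\R^3$ such that the rescalings of $v_k:=g_k-p_k$ at $y_k^*$ converge to a standard catenoid outside a finite set.

\emph{Energy count.} A catenoid has $\int|\mathrm{II}|^2dA=8\pi$. An inverted catenoid has $\int H^2dA=8\pi$ and $\int(H^2-K)\,dA=4\pi$, so its $\int|\mathrm{II}|^2dA$ is $24\pi$. These two limits use up the total $4\W(f_k)\le32\pi+o(1)$. Thus $|\mathrm{II}|^2dA$ concentrates nowhere for $v_k$, and the exceptional set $S$ is empty for every sequence of heights. This proves (iii) for $v_k$.

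\emph{Growth.} Write $\Lambda=\Lambda^{v_k}$. By \eqref{Lambda}, the oscillation of $\Lambda'$ on each of the intervals $[R,y_k^*-R]$ and $[y_k^*+R,2\pi b_k-R]$ is small when $R$ and then $k$ are large. Near $y_k^*$ the function $\Lambda-\Lambda(y_k^*)$ converges to $\log\cosh(y-y_k^*)$. So $\Lambda'$ is close to $-1$ on the first interval and close to $1$ on the second. Periodicity gives $y_k^*=\pi b_k+o(b_k)$.

For $y\in[0,2\pi b_k]$ and $s$ between $y$ and $y_k^*$ we also obtain $\Lambda(s)\le\Lambda(y)-\frac12|y-s|+C$. Integrating $\partial_yv_k$ from $y_k^*$ therefore gives
\begin{equation}\label{growth}
|v_k(x,y)|\le Ce^{\Lambda(y)} .
\end{equation}
In \eqref{growth} let first $k\to\infty$ at fixed $y>0$, and then $y\to\infty$. This shows $p_k\to0$, so $v_k$ converges to $I\circ\mathcal C$.

\emph{Far heights.} At far heights the limit of the rescalings of $v_k$ has $\mathrm{II}=0$ and mean conformal factor $-\epsilon y$. Its $\lambda$ is harmonic and differs from $-\epsilon y$ by a bounded function of mean zero, so $\lambda=-\epsilon y$. Hence the limit is $e^{-\epsilon y}\Re(Ee^{-ix})+p$ with $E\in\V$. By \eqref{growth}, $p=0$.

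None of the three kinds of limit meets the origin. So for large $k$ the map $u_k=I\circ v_k$ is a smooth immersion, and its limits are the inversions of those of $v_k$. In particular they are a catenoid at $0$ and an inverted catenoid at $y_k^*$. The same energy count proves (iii) for $u_k$. The statement on $(\Lambda^{u_k})'$ then follows from \eqref{Lambda} as above.
\end{proof}

\subsection{Step 3: Splitting the energy}
We now drop the index $k$ from $u,v,y^*$ and $b$. By Proposition \ref{structure}(iii) there are heights
\[
s_1\in\big[\tfrac13\pi b,\tfrac23\pi b\big],\qquad s_2\in\big[\tfrac43\pi b,\tfrac53\pi b\big]
\]
at which $\oint|\mathrm{II}|^2e^{2\lambda}dx=o(1/b)$ for both $u$ and $v$. Put $s_0=s_2-2\pi b$.

\begin{Lem}\label{split}
We have
\[
\W(f_k)=8\pi+\int_{s_0<y<s_1}H_u^2\,dA_u+\int_{s_1<y<s_2}H_v^2\,dA_v+o(1/b).
\]
\end{Lem}

\begin{proof}
Write $\W=\int(H^2-K)\,dA$. Evaluate the integrand with $u$ on $(s_0,s_1)$ and with $v$ on $(s_1,s_2)$. By \eqref{Lambda} the two curvature terms contribute
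\[
2\pi\big[(\Lambda^u)'\big]_{s_0}^{s_1}+2\pi\big[(\Lambda^v)'\big]_{s_1}^{s_2}.
\]
On the circles $y=s_j$ the squared length of $N$ is $o(1/b)$. By \eqref{connection} and Lemma \ref{holonomy}, each of the four derivatives is within $o(1/b)$ of an integer. By Proposition \ref{structure}(ii) this integer is $1$ at the upper limits and $-1$ at the lower limits.
\end{proof}

\subsection{Step 4: The horizontal curve}

\begin{Pro}\label{curve}
Assume that $b_k(\W(f_k)-8\pi)\to\Theta<\infty$. Then there is a horizontal curve $E$ with twist $a$ and
\[
\int_0^1|E'|^2d\sigma\le2\Theta .
\]
If $y_k$ is far and $y_k/2\pi b_k\to\sigma$, then the vector in Proposition \ref{structure}(ii) is $E(\sigma)$.
\end{Pro}

\begin{proof}
Let $(h,y_0)$ stand for $(u,0)$ on $[s_0,s_1]$ and for $(v,y^*)$ on $[s_1,s_2]$. Put $\varphi=He^\lambda$, computed for $h$, and $\|\varphi\|^2=\oint\varphi^2dx$. Lemma \ref{split} gives
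\begin{equation}\label{phi}
b\int_{s_0}^{s_2}\|\varphi\|^2dy\longrightarrow\Theta .
\end{equation}

\emph{The first Fourier mode.} The function $X(y)=\frac1\pi\oint he^{ix}dx\in\C^3$ satisfies
\[
X''-X=G:=\frac2\pi\oint\varphi\,e^\lambda N\,e^{ix}dx .
\]
Put $P=X\pm X'$, where $\pm$ is the sign of $y-y_0$. Then $P'=\pm(P+G)$. Hence $E_k:=\sqrt2\,P/|P|$ satisfies
\begin{equation}\label{ode}
E_k'=\pm\Big(\tilde G-\tfrac12\Re\langle\tilde G,E_k\rangle E_k\Big),\qquad \tilde G=\sqrt2\,G/|P| .
\end{equation}
This defines $E_k$ on the four intervals between $s_0,\,0,\,s_1,\,y^*,\,s_2$.

For a standard catenoid with vector $E$ one finds $P=e^{|y-y_0|}E$. For the planar limits of Proposition \ref{structure}(ii) one finds $P=2e^{\Lambda}E$. Every sequence of heights has a subsequence with a limit of one of these two kinds. Consequently:
\begin{itemize}
\item $|P|\ge ce^{\Lambda}$ for a constant $c>0$, so $E_k$ is well defined and $|E_k'|\le C\|\varphi\|$;
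\item the distance from $E_k$ to $\V$ tends to zero uniformly;
\item the jumps of $E_k$ at $0$, $s_1$ and $y^*$ tend to zero.
\end{itemize}
At $s_1$ we have used that $u$ and $v$ have the same limit vector. The same holds at $s_2$. Moreover, $u(x+2\pi a_k,y+2\pi b)=u(x,y)$ implies $X(y+2\pi b)=e^{2\pi ia_k}X(y)$ for $u$. Therefore
\begin{equation}\label{twist}
E_k(s_2)=e^{2\pi ia_k}E_k(s_0)+o(1).
\end{equation}

\emph{Estimates.} By \eqref{phi} and Cauchy--Schwarz, the variation of $E_k$ on $|y-y_0|\le\sqrt b$ tends to zero.

Along any sequence of heights with $|y-y_0|\ge\sqrt b$ the limit is planar. Then $|P|e^{-\Lambda}\to2\sqrt2$, and $e^{\lambda-\Lambda}N$ converges in $L^2$ on the circle to a constant unit normal of the limit plane. So, uniformly on this region,
\[
\tilde G=\Big(\frac1\pi\oint\varphi e^{ix}dx\Big)\nu+o(1)\|\varphi\|,
\]
where $\nu=\nu(y)\in\R^3$ is a unit vector with $\langle\nu,E_k\rangle=o(1)$. Since $\varphi$ is real, Bessel's inequality gives $\big|\oint\varphi e^{ix}dx\big|^2\le\pi\|\varphi\|^2$. With \eqref{ode} we obtain
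\begin{equation}\label{sharp}
\pi|E_k'|^2\le(1+o(1))\|\varphi\|^2,\qquad |\langle E_k',E_k\rangle|\le o(1)\|\varphi\| .
\end{equation}

\emph{The limit.} Rescale by $\sigma=y/2\pi b$, and remove the two regions $|y-y_0|<\sqrt b$, which shrink to points. By \eqref{phi} and \eqref{sharp}, on the remaining four intervals
\[
\int|\partial_\sigma E_k|^2d\sigma=2\pi b\int|E_k'|^2dy\le2\Theta+o(1),\qquad \int|\langle\partial_\sigma E_k,E_k\rangle|^2d\sigma\to0 .
\]
The four pieces converge uniformly and weakly in $W^{1,2}$, and their limits join continuously. They form a horizontal curve in $\V$ on an interval of length one. By \eqref{twist} it extends to a curve with twist $a$. The last assertion follows from the uniform convergence.
\end{proof}

\begin{Pro}\label{cross}
If $a>0$ in Proposition \ref{curve}, then $f_k$ is not injective for large $k$.
\end{Pro}

\begin{proof}
Let $n=n(E)$, and suppose that $n(\sigma)=\pm n(-\sigma)$ for all $\sigma\in[0,\frac12]$. By continuity the sign is $+$. Then $E(\sigma)$ and $E(-\sigma)$ solve the same linear equation $E'=-(E\cdot n')n$ with the same initial value. So $E(\frac12)=E(-\frac12)$, which contradicts $0<a\le\frac12$. Hence there is $\sigma\in(0,\frac12)$ for which the planes $n(\sigma)^\perp$ and $n(-\sigma)^\perp$ differ.

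By Proposition \ref{structure}, $\Lambda^u(y)-\Lambda^u(0)=|y|+o(b)$ for $|y|\le\pi b$. So there are heights $y_k^\pm=\pm2\pi b\sigma+o(b)$ with $\Lambda^u(y_k^+)=\Lambda^u(y_k^-)$. The rescalings of $u$ at these heights have the same scale factor. They converge locally uniformly to parametrizations of the two planes with the origin removed.

Choose a point $p\ne0$ on both planes. Take a small disc about $p$ in the first plane, and a short segment through $p$ in the second which is transversal to the first. Their intersection has degree $\pm1$, so it persists under uniformly small perturbations. Thus two disjoint annuli of the torus have intersecting images.
\end{proof}

\subsection{Proof of the Main Theorem}
Take any sequence $(a_k,b_k)$ with $b_k\to\infty$ and $a_k\to a$, and conformal immersions $f_k$ with $\W(f_k)\le\omega(a_k,b_k)+b_k^{-2}$. By Proposition \ref{upper} and Lemma \ref{split}, the numbers $b_k(\W(f_k)-8\pi)$ converge along a subsequence to some $\Theta$ with $0\le\Theta\le2\pi^2a(2-a)$. Proposition \ref{curve} and Lemma \ref{iso} give
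\begin{equation}\label{equality}
4\pi^2a(2-a)\le\int_0^1|E'|^2d\sigma\le2\Theta .
\end{equation}
So $\Theta=2\pi^2a(2-a)$. As the sequence was arbitrary, \eqref{asymp} holds uniformly in $a$.

In particular $\omega(a,b)<12\pi$ for all large $b$, and Theorem \ref{existence} provides smooth minimizers. If $a\ge a_0$ and $b$ is large, then $\omega(a,b)>8\pi$ by \eqref{asymp}. A sequence of embedded minimizers with $a_k\ge a_0$ and $b_k\to\infty$ would contradict Proposition \ref{cross}. \qed

\begin{Rem}
For sequences of minimizers equality holds in \eqref{equality}. By Lemma \ref{iso}, the normals of their tangent planes therefore precess uniformly, in the limit, once around a circle of radius $\sqrt{a(2-a)}$. Proposition \ref{cross} also applies to non-minimizers: embedded tori with $a\ge a_0$ and $b\to\infty$ satisfy $b(\W-8\pi)\to\infty$.
\end{Rem}

\appendix

\section{A penalized energy for horizontal curves}

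\begin{proof}[Proof of Lemma \ref{iso}]
Lift $E$ by \eqref{spin} to a curve $q$ in $S^3$. Then $\langle q',q\rangle=0$, and $q(\sigma+1)=e^{i\phi}q(\sigma)$ with $\phi=\pi a$ or $\phi=\pi(1+a)$. Expand
\[
q=\sum_{j\in\Z}c_j\,e^{i(\phi+2\pi j)\sigma},\qquad c_j\in\C^2 .
\]
We penalize the energy by the two constraints. Parseval's identity gives
\[
\int_0^1\Big(|q'|^2+2(\pi-\phi)\Im\langle q',q\rangle-\phi(2\pi-\phi)|q|^2\Big)d\sigma=4\pi^2\sum_{j\in\Z}j(j+1)|c_j|^2\ge0 .
\]
Hence $\int_0^1|E'|^2=4\int_0^1|q'|^2\ge4\phi(2\pi-\phi)$. The right hand side is $4\pi^2a(2-a)$ or $4\pi^2(1-a^2)$, and the first value is the smaller one for $a\le\frac12$.

The zero directions of the penalized energy are the modes $j=0$ and $j=-1$. So in the case of equality $q=e^{i\phi\sigma}(c_0+c_{-1}e^{-2\pi i\sigma})$, and $|q|=1$ forces $c_0\perp c_{-1}$. Then $n(E)$, which is the image of $q$ under the Hopf map, runs once through a round circle. Its speed is $|E'|=2\pi\sqrt{a(2-a)}$.
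\end{proof}

\end{document}
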